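\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cons}[thm]{Construction}
\newtheorem{exa}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\aA}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
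\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Zlim}{Z_{\mathrm{lim}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}

\title{Quantum periods of log terminal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the quantum period of a klt log Fano pair, and we determine how it behaves in an arbitrary $\QQ$-Gorenstein family of such pairs. The period of the very general fiber is obtained from that of the central fiber by a polynomial substitution with non-negative integer coefficients. The formula holds at the level of cycles, in every dimension, and requires no torus action, log smooth structure, or crepant resolution. We apply it to cones, spherical varieties, and toric varieties.
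\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantum period of a Fano manifold $X$ is the generating series of Gromov--Witten invariants
\[
G_X(\tau)=1+\sum_{\beta\neq 0}\left\langle \psi^{-K_X\cdot\beta-2}[\pt]\right\rangle_{0,1,\beta}\,\tau^{-K_X\cdot\beta}.
\]
It is a component of Givental's $J$-function, see \cite{Giv}, and it is the invariant on which the classification of Fano varieties by mirror symmetry is built; see \cite{CCGGK,CKPT}.

Degeneration is one of the main ways to compute Gromov--Witten invariants. The general formulas require the family to be semistable or log smooth; see \cite{Li,ACGS}. Degenerations of Fano varieties are usually of another nature. In moduli theory and in mirror symmetry, the central fiber is an irreducible Fano variety with Kawamata log terminal (klt) singularities, and the total space is only $\QQ$-Gorenstein. Such a fiber has no Gromov--Witten theory in general. Semistable reduction replaces it by a union of components about which very little is known.

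Two cases have received most of the attention. For nodal threefolds, Li--Ruan \cite{LR} compare a smoothing with a small resolution, and further transitions are worked out in \cite{IX}. For a toric central fiber and a smooth general fiber, Batyrev \cite{Bat} predicted that the quantum period is computed by a Laurent polynomial. This is now known by symplectic methods, which count holomorphic discs on a Lagrangian torus coming from the torus action; see \cite{NNU,Ton,GM}. Johnston \cite[Section~1]{Joh} asks for a notion of quantum period for singular varieties, and whether the period of a Fano manifold is determined by that of a singular toric degeneration. The question makes sense for every klt degeneration, and at that level of generality neither a small resolution nor a torus is available.

In this paper, we answer it for all klt degenerations. We also allow a boundary divisor and a singular general fiber. A klt log Fano pair $(X,B)$ has finitely many divisorial valuations of log discrepancy at most $1$ centered on its singular locus or on $B$. We introduce a variable $y_v$ for each of them, and we define a series $G_{X,B}(y,\tau)$ from the free rational curves whose contacts with these loci are given by such valuations. For a Fano manifold it is the usual quantum period; see Proposition~\ref{GW}. Given a family $(X_s,B_s)$ of klt log Fano pairs over a curve, we construct polynomials $\Phi_v(y)$ with non-negative integer coefficients, one for each valuation $v$ of the central fiber, and we prove two statements:
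\begin{itemize}
\item a product formula for the multiplicities of the limit of the cycle of free curves, which gives
\[
G_{X_s,B_s}(y,\tau)=G_{X_0,B_0}(\Phi(y),\tau)
\]
for very general $s$; see Theorem~\ref{main};
\item a mirror theorem when the central fiber is dominated by a toric bundle over a Fano manifold; see Theorem~\ref{mirror}.
\end{itemize}
In particular, the quantum period of any $\QQ$-Gorenstein smoothing of a klt Fano variety $X_0$ is determined by $X_0$ and finitely many non-negative integers. With a boundary, the first statement covers rational curves with arbitrary tangencies to a smooth divisor that acquires log canonical singularities; see Example~\ref{tangency}. The second applies for instance to every spherical Fano variety.

We call the first statement the \textit{klt specialization theorem}. Its proof uses no virtual class. A curve of the central fiber usually passes through singular points, where its deformations are obstructed. We replace a neighborhood of each contact point by a smooth \textit{chart}. We then consider the \textit{fillings} of this chart, which are its deformations along which the pluri-anticanonical sections remain holomorphic. After a filling is chosen at every contact point, the curve lies in a smooth total space and deforms without obstruction. The main point is the converse: every family of free curves specializing to a general curve of the limit arises in this way, from a unique choice of fillings. The polynomial $\Phi_v$ counts the fillings.

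\subsubsection*{A note on orbifolds} When $X$ has quotient singularities, orbifold Gromov--Witten theory provides another quantum period, with parameters from the twisted sectors; see \cite{ACC,OP}. We do not compare it with ours, and all our statements on singular varieties refer to Definition~\ref{period}.

\subsubsection*{Future works} For a valuation of log discrepancy $1$, fillings depend only on the germ of the family along its center. We classify them in Proposition~\ref{edges} for toric centers of codimension two. For smaller log discrepancy, fillings can contain rational curves of the central fiber, and we have no general method to count them.

\subsubsection*{Related works} The description of the $J$-function by equivariant integrals on spaces of quasimaps is due to Givental \cite{Giv}. Braverman \cite{Bra} uses volumes of spaces of based quasimaps for flag varieties. Mandel \cite{Man} and Johnston \cite{Joh} show that quantum periods are enumerative in the presence of a suitable anticanonical divisor. Like Keel--Yu \cite{KY}, they use the freeness of curves through a general point, as we do. He--Sheshmani \cite{HS} and He--Sheshmani--Yau \cite{HSY} study terminal threefolds under divisorial contractions and flips, and a comparison of contact orders with discrepancies appears in \cite{HSY}. The integer in Lemma~\ref{index} is an algebraic counterpart of the Maslov index used in \cite{GM}. Barrott--Nabijou \cite{BN} treat maximally tangent curves to a degenerating hypersurface by virtual methods.

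\section{Quantum periods of log Fano pairs}\label{sec2}
The aim of this section is to define the period of a singular pair and to identify it in the smooth case.

\subsubsection*{Conventions}
We work over $\CC$, and $\NN$ contains $0$. A \textit{log Fano pair} $(X,B)$ is a projective klt pair of dimension $n\geq1$, with $B$ an effective $\QQ$-divisor and $-(K_X+B)$ ample. We write $A$ for the log discrepancy, and $X^\circ$ for the complement of $\Supp B$ in the smooth locus. We fix $r>0$ such that $rB$ is integral and $L=-r(K_X+B)$ is a very ample Cartier divisor. We also fix a basis $x_0,\dotsc,x_R$ of $H^0(X,L)$, viewed as rational sections of $\omega^{-r}$ on any smooth model. The degree $\deg f$ of a curve is taken with respect to $-(K_X+B)$. A family of curves is \textit{dominant} if its members cover a dense subset.

\subsection{Junior valuations}
We borrow the following adjective from \cite{IR}.

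\begin{dfn}
Let $F$ be a prime divisor over $X$ and $m\geq1$ an integer. The valuation $v=m\ord_F$ is \textit{junior} if its center is disjoint from $X^\circ$ and $A(v):=mA(F)\leq1$. We denote by $V(X,B)$ the set of junior valuations.
\end{dfn}

Take a projective resolution $\nu\colon Y\to X$ which is an isomorphism over $X^\circ$ and such that $E=Y\setminus X^\circ$ is a simple normal crossing divisor. Let $E_\alpha$ be its components, and put $A_\alpha=A(E_\alpha)$. Then $rA_\alpha$ is a positive integer and
\begin{equation}\label{discr}
-K_Y-E=-\nu^*(K_X+B)-\sum_\alpha A_\alpha E_\alpha .
\end{equation}
Every prime divisor $F$ over $Y$ satisfies
\begin{equation}\label{discr2}
A(F)=A_{Y,E}(F)+\sum_\alpha A_\alpha\ord_F(E_\alpha),
\end{equation}
where the first term is a non-negative integer. If $\ord_F$ is junior, the sum is positive, so the first term vanishes. Hence $F$ is monomial with respect to $E$, with bounded weights. It follows that $V(X,B)$ is finite. After blowing up strata, we can assume that every junior valuation is a multiple of some $\ord_{E_\alpha}$. We then say that $Y$ is \textit{adapted}, and we fix such a resolution.

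Let $f\colon\PP^1\to X$ be a map meeting $X^\circ$. We denote its lift to $Y$ by the same letter, and we set
\[
a_p=\sum_\alpha A_\alpha\ord_p(f^*E_\alpha),\qquad p\in\PP^1 .
\]
We call $p$ a \textit{contact point} if $a_p>0$.

\begin{lem}\label{kind}
If $0<a_p\leq1$, then $f(p)$ lies on a single component $E_\alpha$. Moreover, $v=\ord_p(f^*E_\alpha)\ord_{E_\alpha}$ is junior and $A(v)=a_p$.
\end{lem}

\begin{proof}
The monomial valuation with weights $\ord_p(f^*E_\alpha)$ has log discrepancy $a_p$, so it is junior. If two of its weights were positive, it would not be a multiple of any $\ord_{E_\alpha}$.
\end{proof}

We call $v$ the \textit{kind} of the contact point. We say that $f$ has \textit{type} $k\in\NN^{V(X,B)}$ if $a_p\leq1$ for all $p$ and there are exactly $k_v$ contact points of kind $v$.

\subsection{Free curves}
Let $\cT_f\subset f^*T_Y$ be the subsheaf generated by $f^*T_Y(-\log E)$ and $df(T_{\PP^1})$. Let $z$ be a coordinate on $\PP^1$. As a section of $f^*T_Y(-\log E)$, the vector $df(\partial_z)$ has a simple pole at each contact point. Thus \eqref{discr} gives
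\begin{equation}\label{degree}
d(f):=\deg\cT_f=\deg f+\sum_{p\ \mathrm{contact}}(1-a_p).
\end{equation}
We call $f$ \textit{free} if $\cT_f$ is globally generated. Constant maps are free, with $d(f)=0$.

\begin{lem}\label{free}
\begin{enumerate}
\item Let $M\subset\Mor(\PP^1,Y)$ be an irreducible dominant family. Then a general $f\in M$ is free, and $\dim M\leq n+d(f)$.
\item Every map passing through a very general point of $X$ is free.
\item A non-constant free map satisfies $d(f)\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be a smooth subvariety over which the contact points form an \'etale cover and have constant orders. Near a contact point, an equation of $E_\alpha$ pulls back to a unit times a power of $z-p$, where $p$ is a function on $M$. For $\eta\in T_fM$, the vector $\eta+\eta(p)\partial_z$ is tangent to $\{z=p\}$, so it maps to a section of $f^*T_Y(-\log E)$. Therefore
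\begin{equation}\label{tangent}
T_fM\subset H^0(\cT_f).
\end{equation}
If $\PP^1\times M\to Y$ is a submersion at some point $(z,f)$, then $\cT_f$ is generically generated by global sections. On $\PP^1$, this implies that it is globally generated, with $h^0(\cT_f)=n+d(f)$. Generic smoothness now gives (1). It also gives (2), since the maps meeting $X^\circ$ form a countable union of such subvarieties. For (3), the bundle $\cT_f$ is globally generated and receives a non-zero map from $\cO(2)$.
\end{proof}

Denote by $M(k,d)$ the set of free maps of type $k$ with $d(f)=d$.

\begin{lem}\label{dim}
For each $d$, only finitely many $M(k,d)$ are non-empty. Each of them is a finite union of irreducible dominant families of dimension $n+d$.
\end{lem}

\begin{proof}
We have $\deg f\leq d$, so the maps to $X$ form a bounded family. By Noetherian induction, so do their lifts. Let $f\in M(k,d)$ have $l$ contact points. Every component of $\Mor(\PP^1,Y)\times(\PP^1)^l$ through the corresponding point has dimension at least $n-K_Y\cdot f+l$; see \cite[Theorem~II.1.2]{Kol}. Prescribing the contact orders imposes $E\cdot f$ equations. Nearby solutions have type $k$, because the numbers $E_\alpha\cdot f$ are locally constant, and they are free by semicontinuity. Hence every component has dimension at least $n+d$. At its general point, \eqref{tangent} is then an equality, which gives both the dimension and the dominance.
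\end{proof}

\subsection{Quasimaps and volumes}
Let $P_d$ be the projective space of $(R+1)$-tuples of binary forms of degree $rd$. A point $u\in P_d$ is called a quasimap. It amounts to an underlying map $f\colon\PP^1\to\PP^R$ and a base divisor $\sum b_p\,p$. To $f\in M(k,d)$ we attach the quasimap $u_f$ with underlying map $f$ and base divisor
\[
\sum_{p\ \mathrm{contact}}r(1-a_p)\,p .
\]
It belongs to $P_d$ by \eqref{degree}. We denote by $Z(k,d)\subset P_d$ the closure of the set of these quasimaps, viewed as a reduced cycle of dimension $n+d$.

Take $x\in X$ with homogeneous coordinates $\hat x$. The quasimaps with no base point at $\infty$ and with $f(\infty)=x$ form the space
\[
\aA_d(x)=\left\{\hat xz^{rd}+u_1z^{rd-1}+\dotsb+u_{rd}\right\}.
\]
Rescaling $z$ gives a $\CC^*$-action with weight $j$ on $u_j$. We call its fixed point the vertex. For an invariant subvariety $C$ of dimension $d$, we set
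\[
\vol(C)=\lim_{q\to1}(1-q)^d\sum_j\dim\CC[C]_j\,q^j .
\]
Equivalently, the equivariant integral of $1$ over $C$ is $\vol(C)\hbar^{-d}$. This number is a positive rational, and it is preserved by finite birational equivariant morphisms. Recall that an equivariant morphism between such cones is finite as soon as the preimage of the vertex is the vertex.

Let $Z\subset P_d$ be a $\mathrm{PGL}_2$-invariant variety of dimension $n+d$ consisting of quasimaps to $X$. We put $\vol(Z)=\vol(Z\cap\aA_d(x))$ for general $x\in X$; this is zero unless $Z$ is dominant. We extend it linearly to cycles.

\begin{dfn}\label{period}
The \textit{quantum period} of $(X,B)$ is
\[
G_{X,B}(y,\tau)=\sum_{d,k}\vol(Z(k,d))\,y^k\tau^d\ \in\ \QQ\left[y_v\mid v\in V(X,B)\right][[\tau]] .
\]
\end{dfn}

\begin{rem}
The period does not depend on the choices. By the equality in \eqref{tangent}, a general member of $M(k,d)$ meets each $E_\alpha$ at general points, so $Z(k,d)$ is independent of $Y$. Moreover, the cones obtained from $r$ and from $jr$ both map finitely and birationally onto the one obtained from the linear system $\Sym^jH^0(X,L)$.
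\end{rem}

\subsection{Comparison with Gromov--Witten invariants}
Assume that $X$ is smooth and $B=0$. Then $V(X,B)$ is empty and freeness has its usual meaning. Let $Z(\beta)$ be the closure of the set of free maps of class $\beta$, and put $G_{X,\beta}=\vol(Z(\beta))$. In particular, $G_{X,0}=1$.

\begin{pro}\label{GW}
For $\beta\neq0$ and $d=-K_X\cdot\beta$, we have $G_{X,\beta}=\langle\psi^{d-2}[\pt]\rangle_{0,1,\beta}$. Hence Definition~\ref{period} gives the usual quantum period of a Fano manifold.
\end{pro}

\begin{proof}
Fix a very general $x\in X$. Let $H$ be the stack of genus zero stable maps to $X\times\PP^1$ of class $(\beta,1)$ with no component over $\infty$ and with value $x$ there. It has a $\CC^*$-equivariant virtual class of dimension $d$, and a proper equivariant morphism $\epsilon\colon H\to\aA_d(x)$ which replaces bubbles by base points; see \cite{Giv}. Its fixed locus is the fiber over $x$ of $\overline{\mathcal M}_{0,1}(X,\beta)$. The virtual localization formula \cite{GP} gives
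\[
\int_{[H]^{\mathrm{vir}}}1=\left\langle\frac{[\pt]}{\hbar(\hbar-\psi)}\right\rangle_{0,1,\beta}=\left\langle\psi^{d-2}[\pt]\right\rangle_{0,1,\beta}\hbar^{-d}.
\]

The maps without bubbles are free. They form a smooth open substack of dimension $d$, on which $\epsilon$ is an immersion. Consider an irreducible family of quasimaps in the image of the complement. Its underlying maps $f$ pass through $x$, so they are free and depend on at most $\deg f$ parameters. Let $q$ be the number of base points that move while $f$ is fixed. For a very general member, the bubble at such a point passes through a very general point of $X$. It therefore has degree at least $2$, by Lemma~\ref{free}. The other bubbles have positive degree, and there is at least one bubble. Thus the family has dimension at most $\deg f+q<d$.

Equivariant Chow groups vanish above the dimension, see \cite{EG}, so $\epsilon_*[H]^{\mathrm{vir}}=[Z(\beta)\cap\aA_d(x)]$.
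\end{proof}

\section{Klt specialization theorem}\label{sec3}
We now let the pair vary, and we compute the limits of the cycles $Z(k,d)$.

\begin{dfn}
Let $(S,0)$ be a smooth connected pointed curve. A \textit{family of log Fano pairs} is a flat projective morphism $\cX\to S$ with normal connected fibers, together with an effective $\QQ$-divisor $\cB$ whose support contains no fiber. We require that $-(K_{\cX/S}+\cB)$ be $\QQ$-Cartier and relatively ample, and that every fiber $(X_s,B_s)$ be klt.
\end{dfn}

\begin{nt}
Let $\cX^\circ\subset\cX$ be the open subset with fibers $X_s^\circ$. We choose $r$ for the whole family. After shrinking $S$, Kawamata--Viehweg vanishing provides relative sections $x_0,\dotsc,x_R$ which form a basis on each fiber. After a finite base change and further shrinking, we have a morphism $\cY\to\cX$ over $S\setminus0$ which is an adapted resolution on each fiber, and whose boundary components have irreducible fibers. It identifies the sets $V(X_s,B_s)$ for $s\neq0$ with a single set $V$. Independently, we fix an adapted resolution $Y_0$ of $X_0$, and we write $V_0=V(X_0,B_0)$.

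For $k\in\NN^V$, let $\cZ(k,d)\subset P_d\times S$ be the closure of the cycle $Z(k,d)$ of the generic fiber. Its fiber over $s$ is the cycle $Z_s(k,d)$ of $(X_s,B_s)$ for all but finitely many $s$. We denote by $\Zlim(k,d)$ the cycle of its fiber over $0$, with the non-dominant components removed. Our task is to express it in terms of the cycles $Z_0(k',d)$ of $(X_0,B_0)$, where $k'\in\NN^{V_0}$.

The letter $\Delta$ denotes a small disc with a possibly ramified finite map onto a neighborhood of $0\in S$. We also write $s$ for its coordinate.
\end{nt}

\subsection{Support of the limit cycle}

\begin{lem}\label{index}
Let $(u_s)_{s\in\Delta}$ be a holomorphic family in $P_d$ such that, for $s\neq0$, we have $u_s=u_{f_s}$ with $f_s$ a free map of type $k$ to $X_s$. Assume that the underlying map $f$ of $u_0$ meets $X_0^\circ$, and let $\sum b_p\,p$ be the base divisor of $u_0$.
\begin{enumerate}
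\item For every $p$, the number $\ell_p:=a_p+b_p/r$ is an integer.
\item If $b_p>0$ and $f(p)\in X_0^\circ$ is very general in the sense of Lemma~\ref{free}, then $\ell_p\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
We can assume $p\neq\infty$, and we write $u_s$ as a tuple of polynomials $u_{s,j}(z)$ depending holomorphically on $s$. Put $f_0=f$.

(1) The quotient $\theta_s=u_{s,j}/(x_j\circ f_s)$ is independent of $j$. It is a meromorphic section of $f_s^*\omega_{Y_s}^{r}$. By \eqref{discr}, its order at a point $q$ is
\[
b_q-\sum_\alpha r(1-A_\alpha)\ord_q(f_s^*E_\alpha)\equiv b_q+ra_q \pmod r,
\]
where $a_q$ and $b_q$ refer to $u_s$. For $s\neq0$, all these orders are divisible by $r$.

Take a small circle $\gamma$ around $p$. For small $s$, the map $f_s$ sends $\gamma$ into $\cX^\circ$, and $\theta_s$ has no zero or pole on $\gamma$. It has a continuous $r$-th root along $\gamma$ if and only if the sum of its orders inside $\gamma$ is divisible by $r$. The existence of such a root is locally constant in $s$. Hence $r$ divides $b_p+ra_p$ at $s=0$.

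(2) The map $\PP^1\times\Delta\dashrightarrow\cX$ is not holomorphic at $(p,0)$. Otherwise, the $u_{s,j}$ would have a common factor vanishing there, so $u_s$ would have base points near $p$ for $s\neq0$. These would be contact points mapping to $\cX^\circ$, which is absurd.

After a base change, we resolve the map by a family of nodal curves. The tree attached at $p$ contains a non-contracted component. Let $C$ be one which is joined to $p$ through contracted components only. Take two sections $z_1(s),z_2(s)$ through distinct general points of $C$, and rewrite $u_s$ in the coordinate $\zeta=(z-z_1)/(z_2-z_1)$. The new family has a limit $u'$ whose underlying map $f'$ is the map on $C$, and $f'(\infty)=f(p)$. By (1), we have $b'_q/r\geq1-a'_q$ at every contact point $q$ of $f'$.

Choose a linear form $h$ which does not vanish at $f(p)$. Then exactly $b_p$ zeros of $h(u_s)$ tend to $p$. The polynomial $h(u')$ has $r\deg f'+\sum_{q\neq\infty}b'_q$ zeros in the $\zeta$-plane, and by Hurwitz's theorem they are limits of some of these $b_p$ zeros. Therefore
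\[
b_p/r\ \geq\ \deg f'+\sum_{q\ \mathrm{contact}}(1-a'_q)\ =\ d(f')\ \geq\ 2,
\]
where the last inequality is Lemma~\ref{free}.
\end{proof}

\begin{pro}\label{support}
Every component of $\Zlim(k,d)$ is a component of $Z_0(k',d)$ for some $k'\in\NN^{V_0}$.
\end{pro}

\begin{proof}
Let $Z$ be a component; it has dimension $n+d$. Let $u\in Z$ be very general, with underlying map $f$. By curve selection, Lemma~\ref{index} applies to $u$. Call a point special if it is a contact point or a base point. At a special point, $\ell_p$ is a positive integer; this is where we use that the $A_\alpha$ are positive.

Let $q$ be the number of base points which are not contact points. On a dense open subset of $Z$, the fibers of $u\mapsto f$ have dimension at most $q$. We have $d=\deg f+\sum b_p/r$, so Lemma~\ref{free} and \eqref{degree} give
\[
n+d\ \leq\ n+d(f)+q\ =\ n+d-\sum_{p\ \mathrm{special}}(\ell_p-1).
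\]
Hence $\ell_p=1$ at all special points, and the fibers have dimension exactly $q$. If $q>0$, the corresponding base points move freely while $f$ is fixed. They then map to very general points of $X_0$, which contradicts Lemma~\ref{index}(2). So $q=0$, and at each contact point we have $a_p\leq1$ and $b_p=r(1-a_p)$. Thus $f$ is free of some type $k'$, with $d(f)=d$ and $u=u_f$. We conclude by Lemma~\ref{dim}.
\end{proof}

\subsection{Charts and fillings}
Let $v=m\ord_{E_v}\in V_0$, and let $e\in E_v\subset Y_0$ be a point on no other boundary component. Choose coordinates $t_1,\dotsc,t_n$ at $e$ with $E_v=\{t_1=0\}$. The \textit{chart} of $v$ at $e$ is the germ
\[
\varphi\colon U=(\CC^n,0)\longrightarrow Y_0,\qquad(w,t_2,\dotsc,t_n)\longmapsto(w^m,t_2,\dotsc,t_n).
\]
It is unique up to isomorphism.

A generically \'etale meromorphic map identifies the canonical bundles on a dense open set, so it pulls each $x_j$ back to a meromorphic section of $\omega^{-r}$. Near $e$, the sheaf generated by the $x_j$ has the generator $t_1^{r(1-A(E_v))}(\partial_{t_1}\wedge\dotsb\wedge\partial_{t_n})^r$. Hence the $\varphi^*x_j$ are holomorphic and generate
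\begin{equation}\label{chart}
w^{r(1-A(v))}\,\omega_U^{-r}.
\end{equation}
This is the origin of the base divisor of $u_f$.

\begin{dfn}
A \textit{filling} of $\varphi$ is a germ of a meromorphic map $F\colon U\times\Delta\dashrightarrow\cX$ over $S$, generically \'etale on fibers, such that the relative sections $F^*x_j$ of $\omega_U^{-r}$ are holomorphic and restrict to $\varphi^*x_j$ at $s=0$. We identify two fillings if, after a finite base change, they differ by an automorphism of the germ $U\times\Delta$ over $\Delta$ which is the identity at $s=0$. We denote the set of fillings by $\Fil(v,e)$.
\end{dfn}

The sections $F^*x_j$ are homogeneous coordinates for $F$. At the points with $s=0$ and $w\neq0$, a filling is therefore holomorphic, and it is a local isomorphism onto $\cX^\circ\times_S\Delta$.

\begin{lem}\label{generic}
Let $F$ be a filling, and let $\Gamma\subset U\times\Delta$ be a prime divisor dominating $\Delta$. At a general point of $\Gamma$, the map $F$ is either a local isomorphism onto $\cX^\circ\times_S\Delta$, or a family of charts of some valuation $v(\Gamma)\in V$.
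\end{lem}

\begin{proof}
At such a point, $F$ lifts holomorphically to $\cY$. Let $w',t'_2,\dotsc,t'_n$ be relative coordinates with $\Gamma=\{w'=0\}$, and put $a=\sum A_\alpha\ord_\Gamma(F^*E_\alpha)$. A generator of the relative log canonical bundle of $\cY$ pulls back to a unit times
\[
(w')^h\,\frac{dw'}{w'}\wedge dt'_2\wedge\dotsb\wedge dt'_n,\qquad h\in\NN .
\]
By \eqref{discr}, the minimal order of the $F^*x_j$ along $\Gamma$ is $r(1-h-a)$. Thus $h+a\leq1$.

If $a=0$, the form above is holomorphic, so $h=1$ and $F$ is a local isomorphism. If $a>0$, then $h=0$ and $a\leq1$. As in Lemma~\ref{kind}, a single order $m=\ord_\Gamma(F^*E_\alpha)$ is non-zero, and $m\ord_{E_\alpha}$ is junior. We can arrange that an equation of $E_\alpha$ pulls back to $(w')^m$. The equality $h=0$ then says that $w'$ and the other coordinates of $\cY$ form a coordinate system.
\end{proof}

Finitely many divisors $\Gamma$ through the origin are of the second sort. Each of them restricts at $s=0$ to a multiple $\mu(\Gamma)\{w=0\}$. We define the \textit{type} of the filling as
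\[
k(F)=\sum_\Gamma\mu(\Gamma)\,[v(\Gamma)]\ \in\NN^V .
\]

\begin{exa}
Take the constant family $\PP^2$ with boundary $\frac12D_s$, where $D_s$ is the conic $z_1z_2+s^2=0$. The blow-up of the node of $D_0$ gives a junior valuation, with chart $(z_1,z_2)=(cw,w/c)$. The two maps
\[
(z_1,z_2)=\left(c(w\mp s),\ (w\pm s)/c\right)
\]
satisfy $z_1z_2+s^2=w^2$, and their Jacobian is a unit times $w$. They are fillings of type $[2\ord_{D_s}]$. They correspond to the two tangent lines through a general point, which both specialize to the line through the node.
\end{exa}

\subsection{Gluing}\label{secglue}
We fix a component $Z$ of $Z_0(k',d)$. By Abhyankar's lemma, we can choose $\Delta$ so ramified that the normalization $\cN$ of $\bigcup_k\cZ(k,d)\times_S\Delta$ has a generically reduced central fiber $\cN_0$. Let $u=u_f$ be a general point of $Z$. A \textit{branch} at $u$ is the germ of $\cN$ at a point above $(u,0)$; there may be none. On each branch, $\cN\to\Delta$ is smooth and $\cN_0\to Z$ is a local isomorphism. The multiplicity of $Z$ in $\Zlim(k,d)$ is the number of branches lying over $\cZ(k,d)$. A further base change does not alter the set of branches.

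Let $p_1,\dotsc,p_l$ be the contact points of $f$, with kinds $v_i$ and images $e_i=f(p_i)$. Let $\varphi_i\colon U_i\to Y_0$ be the corresponding charts. On a small disc $D_i$ around $p_i$, we choose a lift $f_i\colon D_i\to U_i$ of $f$. It is transverse to $\{w=0\}$. The bundle $f_i^*T_{U_i}$ is spanned by $df_i(\partial_z)$ and the logarithmic vector fields, so it equals $\cT_f|_{D_i}$.

\begin{cons}\label{glue}
Take fillings $F_i\in\Fil(v_i,e_i)$, defined over a common $\Delta$, and shrink the discs accordingly. We glue the following manifolds:
\begin{itemize}
\item a neighborhood in $\PP^1\times(\cX^\circ\times_S\Delta)$ of the graph of $f$, over the complement of smaller discs around the $p_i$;
\item for each $i$, a neighborhood of the graph of $f_i$ in $D_i\times U_i\times\Delta$.
\end{itemize}
The gluing map is $\mathrm{id}\times F_i$. Over a closed annulus, it is a local isomorphism along the graph and is injective on it, so it is an isomorphism near the graph. We obtain the germ of a manifold $\cW$ along a compact curve $\sigma$, with a submersion $\cW\to\PP^1\times\Delta$ such that $\sigma$ is a section over $\PP^1\times0$. The normal bundle $N_\sigma$ sits in an exact sequence
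\[
0\longrightarrow\cT_f\longrightarrow N_\sigma\longrightarrow\cO\longrightarrow0 .
\]
It is therefore globally generated, with $H^1(N_\sigma)=0$. By Kodaira's theorem \cite{Kod}, the deformations of $\sigma$ form a universal family over a smooth germ $\Sigma$ with tangent space $H^0(N_\sigma)$. Each of them is a section over some $\PP^1\times s$. Both $\Sigma\to\Delta$ and the evaluation map $\PP^1\times\Sigma\to\cW$ are submersions.

The $x_j$ and the $F_i^*x_j$ glue to holomorphic sections of $\omega^{-r}_{\cW/\PP^1\times\Delta}$. This line bundle has degree $rd$ on our curves, so we get a map $\Sigma\to P_d\times\Delta$.

On the central fiber $\Sigma_0$, this map is $f'\mapsto u_{f'}$, by \eqref{chart}. It is an injective map $\Sigma_0\to Z$ of smooth germs of the same dimension, hence an isomorphism. In particular, $\Sigma\to P_d\times\Delta$ is an embedding.

Since the evaluation map is a submersion, a general curve of $\Sigma$ meets the divisors of Lemma~\ref{generic} transversally and at general points. It meets $\Gamma$ exactly $\mu(\Gamma)$ times. It therefore defines a free map $f'$ to some $X_s$, of type $k=\sum_ik(F_i)$, and its quasimap is $u_{f'}$ by \eqref{chart}. As $\dim\Sigma=n+d+1$, the germ $\Sigma$ is a branch at $u$ lying over $\cZ(k,d)$.
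\end{cons}

\begin{rem}\label{submersion}
The central fibers of $\cW$ and $\Sigma$ only involve the charts, so they exist even when there are no fillings. They show that $u\mapsto e_i$ is a submersion from the germ of $Z$ to $E_{v_i}$. They also show that a general member of $Z$ avoids any given subset of codimension two in $Y_0$, and is transverse to any given prime divisor outside the boundary.
\end{rem}

\begin{pro}\label{bijection}
Construction~\ref{glue} is a bijection from $\prod_i\Fil(v_i,e_i)$ onto the set of branches at $u$.
\end{pro}

\begin{proof}
Write a branch as $T\times\Delta$, where $T$ is the germ of $Z$ at $u$. We fix $i$, and we consider the universal map
\[
\Psi\colon D_i\times T\times\Delta\dashrightarrow\cX,
\]
whose homogeneous coordinates are the holomorphic functions $u_j$ given by the quasimaps. At $s=0$, we have $\Psi=\varphi_i\circ\rho_0$ for a holomorphic map $\rho_0\colon D_i\times T\to U_i$ extending $f_i$. By Remark~\ref{submersion}, there are coordinates $\lambda_2,\dotsc,\lambda_n,\eta_0,\dotsc,\eta_d$ on $T$ in which the $\lambda_b$ are the coordinates of the contact point on $E_{v_i}$. Put $T'=\{\eta=0\}$. Then $\rho_0$ restricts to an isomorphism of germs $D_i\times T'\simeq U_i$.

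\smallskip
\textit{Step 1: Jacobians.} Let $\theta$ be a wedge product of $n$ coordinate vector fields of $D_i\times T$. We define a meromorphic function $J_\theta$, independent of $j$, by
\begin{equation}\label{jac}
u_j\cdot d\Psi(\theta)^{\otimes r}=J_\theta\cdot(x_j\circ\Psi).
\end{equation}
We claim that $J_\theta$ is holomorphic.

This is clear wherever $\Psi$ is holomorphic with values in $\cX^\circ$, in particular near $\partial D_i\times T\times\Delta$. Over a dense open subset of $T\times\Delta$, the map $\Psi$ lifts to $\cY$, and the contact points form smooth divisors $\{z=p\}$ of constant kind $v\in V$. Along such a divisor, choose $j$ such that $x_j$ generates $L$. Then $u_j$ vanishes to order $r(1-A(v))$. The form $x_j^{-1}$ is a function times the $r$-th power of a logarithmic $n$-form. The function pulls back with a zero of order $rA(v)$, and the logarithmic form with at most a simple pole. Hence $J_\theta$ has order at least
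\[
r(1-A(v))+rA(v)-r=0 .
\]
So $J_\theta$ is holomorphic on $D_i$ for a dense open set of parameters. It then coincides with its Cauchy integral along $\partial D_i$, which proves the claim.

\smallskip
\textit{Step 2: the filling.} At $s=0$, the functions $u_j$ and the coefficients of $\varphi_i^*x_j$ composed with $\rho_0$ define the same map. By \eqref{chart}, they also have the same base divisor, so they differ by a unit. Thus $J_\theta|_{s=0}$ is a unit times the $r$-th power of the Jacobian of $\rho_0$ along $\theta$. For
\[
\theta_0=\partial_z\wedge\partial_{\lambda_2}\wedge\dotsb\wedge\partial_{\lambda_n},
\]
it follows that $J_{\theta_0}$ is a unit at $(p_i,u,0)$.

Let $F_i$ be the restriction of $\Psi$ to $D_i\times T'\times\Delta\simeq U_i\times\Delta$. By \eqref{jac}, we have $F_i^*x_j=(u_j/J_{\theta_0})\,\theta_0^{\otimes r}$, which is holomorphic. Hence $F_i$ is a filling of $\varphi_i$.

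\smallskip
\textit{Step 3: factorization.} On a dense open subset, the kernel of the relative differential of $\Psi$ has a unique basis of the form
\[
\kappa_a=\partial_{\eta_a}-h_{a1}\partial_z-\sum_{b\geq2}h_{ab}\partial_{\lambda_b},
\]
with meromorphic coefficients. By Cramer's rule, $h_{ab}^r=\pm J_\theta/J_{\theta_0}$ for a suitable $\theta$. Steps 1 and 2 show that $h_{ab}^r$ is holomorphic, hence so is $h_{ab}$.

The brackets $[\kappa_a,\kappa_{a'}]$ lie in the kernel and have no component along the $\partial_\eta$, so they vanish. The flows of the $\kappa_a$ thus define a holomorphic retraction of germs
\[
\rho\colon D_i\times T\times\Delta\longrightarrow D_i\times T'\times\Delta\simeq U_i\times\Delta .
\]
The ratios $u_j/u_{j'}$ are killed by the $\kappa_a$, so $\Psi=F_i\circ\rho$. At $s=0$, the maps $\rho$ and $\rho_0$ are lifts of the same map through the cyclic cover $\varphi_i$. They agree on $D_i\times T'$, so they are equal.

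\smallskip
We do this for each $i$. The branch then becomes a family of deformations of $\sigma$ in the manifold $\cW$ attached to $(F_1,\dotsc,F_l)$. By universality, it is the branch $\Sigma$. This proves surjectivity.

Finally, suppose that the branch comes from fillings $(F'_1,\dotsc,F'_l)$. The evaluation map of the corresponding $\Sigma$ restricts to a map $D_i\times T'\times\Delta\to U_i\times\Delta$ which equals $\rho_0$ at $s=0$. It is an isomorphism of germs, and it identifies $F_i$ with $F'_i$. This proves injectivity.
\end{proof}

\subsection{Specialization formula}
We say that $v\in V_0$ \textit{occurs} if it is the kind of a contact point for the general member of a component of some $\Zlim(k,d)$.

\begin{lem}\label{constant}
If $v$ occurs, there is a dense Zariski open subset of $E_v$ on which $\Fil(v,e)$ is finite and non-empty, and on which the polynomial
\[
\Phi_v(y)=\sum_{F\in\Fil(v,e)}y^{k(F)}\ \in\ \NN\left[y_{v'}\mid v'\in V\right]
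\]
does not depend on $e$.
\end{lem}

\begin{proof}
Let $Z$ be a component in which $v$ occurs. Take a dense Zariski open subset of $Z$ where Proposition~\ref{bijection} holds, and a connected \'etale cover $Z'$ of it on which the contact points are ordered. At each $u\in Z'$, the set of branches is finite and non-empty. Hence so is each $\Fil(v_i,e_i)$.

Choose representatives of these fillings. For $u'$ near $u$, their germs at the new contact points give maps $\Fil(v_i,e_i)\to\Fil(v_i,e_i')$, which preserve types. The product of these maps is the bijection obtained by following the branches from $u$ to $u'$. So each of them is a bijection. The polynomial attached to $\Fil(v_i,e_i)$ is thus constant on $Z'$. By Remark~\ref{submersion}, the morphism $e_i\colon Z'\to E_{v_i}$ is dominant, so its image contains a dense Zariski open set.
\end{proof}

If $v$ does not occur, we set $\Phi_v=0$. We have now gathered everything needed for the main result.

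\begin{thm}[Klt specialization theorem]\label{main}
Let $(\cX,\cB)\to(S,0)$ be a family of log Fano pairs. For every $d$, we have the following equality of cycles on $P_d$, with coefficients in $\NN[y]$:
\[
\sum_{k\in\NN^V}y^k\,\Zlim(k,d)=\sum_{k'\in\NN^{V_0}}\ \prod_{v\in V_0}\Phi_v(y)^{k'_v}\ Z_0(k',d).
\]
For all $s$ outside a countable subset of $S$, we have
\[
G_{X_s,B_s}(y,\tau)=G_{X_0,B_0}(\Phi(y),\tau).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{support}, it is enough to compare the coefficients of a component $Z$ of some $Z_0(k',d)$. If one of its kinds $v_i$ does not occur, both coefficients vanish by definition. Otherwise, Remark~\ref{submersion} shows that, for general $u\in Z$, every $e_i$ lies in the open set of Lemma~\ref{constant}. The branch attached to $(F_1,\dotsc,F_l)$ lies over $\cZ(\sum k(F_i),d)$. By Proposition~\ref{bijection}, the coefficient on the left is then $\prod_i\Phi_{v_i}(y)$.

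It remains to see that volumes are preserved in the limit. The spaces $\aA_d(x)$ form a $\CC^*$-equivariant vector bundle over $\cX$. Let $\varrho$ be its rank and $\varepsilon$ the product of its weights. The equivariant class of a cycle $Z$ of quasimaps to $X_s$, restricted to this bundle, is the pull-back of an element of $A_*(X_s)_\QQ[\hbar]$. The coefficient of $[X_s]$ in this element is $\varepsilon\vol(Z)\hbar^{\varrho-d}$. Specialization commutes with flat pull-back, preserves dimensions, and sends $[X_s]$ to $[X_0]$; see \cite[Sections~10.1 and~20.3]{Ful}. Hence $\vol(Z_s(k,d))=\vol(\Zlim(k,d))$ for all but finitely many $s$. We conclude by taking volumes in the first equality.
\end{proof}

We single out the cases where one of the sets $V$ and $V_0$ is empty.

\begin{cor}[Smoothings]\label{smoothing}
Let $X$ be a Fano manifold with a $\QQ$-Gorenstein degeneration to a klt Fano variety $X_0$. There are non-negative integers $c_v$, indexed by the junior valuations of $X_0$, such that the Gromov--Witten quantum period of $X$ is $G_X(\tau)=G_{X_0}(c,\tau)$. \qed
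\end{cor}

\begin{cor}[Terminal fibers]
The quantum period is constant in a $\QQ$-Gorenstein family of terminal Fano varieties over a connected smooth curve.
\end{cor}

\begin{proof}
A terminal variety has no junior valuation, so each fiber has the period of the very general one.
\end{proof}

\begin{exa}[Tangency conditions]\label{tangency}
Let $\cX\to S$ be a $\QQ$-Gorenstein family of klt Fano varieties, and let $\cD$ be a $\QQ$-Cartier divisor with $-(K_{\cX/S}+\cD)$ relatively nef. Assume that $(X_0,D_0)$ is log canonical, and that $X_s$ and $D_s$ are smooth and connected for $s\neq0$. For an integer $m\geq2$, the boundary $\cB=(1-1/m)\cD$ defines a family of log Fano pairs, with
\[
V=\left\{\ord_{D_s},\ 2\ord_{D_s},\ \dotsc,\ m\ord_{D_s}\right\}.
\]
As $m$ is arbitrary, Theorem~\ref{main} describes the limits of free curves with any tangency profile along $D_s$.
\end{exa}

\section{Degenerations to toric bundles}\label{sec4}

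\subsection{Mirror theorem}
Let $\TT$ be a torus with cocharacter lattice $N$, and let $\Omega\to Q$ be a principal $\TT$-bundle over a Fano manifold $Q$, possibly a point. If $g\colon\PP^1\to Q$ has class $\beta$, a rational section of $g^*\Omega$ has a divisor $\sum v_ip_i$ with $v_i\in N$. The sum $c(\beta)=\sum v_i$ depends only on $\beta$.

\begin{dfn}
A log Fano pair $(X,B)$ has a \textit{toric bundle model} over $Q$ if there are a smooth projective toric variety $Y'$ for $\TT$ and a birational morphism $\Omega\times^\TT Y'\to X$ which embeds $\Omega$ as an open subset of $X^\circ$.
\end{dfn}

Each $v\in N\setminus0$ then defines a divisorial valuation on $X$. Equations~\eqref{discr} and~\eqref{discr2} hold on the toric bundle, with $E$ replaced by the complement of $\Omega$. They show that
\[
N_1=\{v\in N\setminus0\mid A(v)\leq1\}
\]
is finite and contains $V(X,B)$. The other elements of $N_1$ are the valuations of the prime divisors of $X^\circ\setminus\Omega$. For those, we set $y_v=1$. We write $\xi^v$ for the monomials of $\ZZ[N]$, and $[\xi^v]$ for the extraction of a coefficient.

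\begin{pro}\label{bundle}
If $(X,B)$ has a toric bundle model over $Q$, then
\[
G_{X,B}(y,\tau)=\sum_\beta G_{Q,\beta}\,\tau^{-K_Q\cdot\beta}\,\left[\xi^{c(\beta)}\right]\exp\Big(\tau\sum_{v\in N_1}y_v\xi^v\Big).
\]
\end{pro}

\begin{proof}
Up to the action of $\TT$, a map $f$ meeting $\Omega$ is the same as a map $g$ to $Q$ and a divisor $\sum v_ip_i$ with $\sum v_i=c(\beta)$. Let $f$ be general in a component of $M(k,d)$. By Remark~\ref{submersion}, all $v_i$ lie in $N_1$. Moreover, $g$ moves in a dominant family, so it is free.

Conversely, fix $\beta$ and $\kappa\in\NN^{N_1}$ with $\sum\kappa_vv=c(\beta)$. Consider the maps for which $g$ is free of class $\beta$ and there are $\kappa_v$ points with vector $v$. They form dominant families of dimension $n+d$, where $d=-K_Q\cdot\beta+\sum\kappa_v$. Their general members meet the toric divisors at general points. They are thus free of type $\kappa|_{V(X,B)}$, and $d(f)=d$ by \eqref{discr} and \eqref{degree}. So these families are exactly the components of the spaces $M(k,d)$.

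Fix a general $x\in\Omega$, with image $q\in Q$. The closure $C\subset\aA_d(x)$ of the based maps with data $(\beta,\kappa)$ is equivariantly birational to
\[
C'=\left(Z(\beta)\cap\aA_{-K_Q\cdot\beta}(q)\right)\times\prod_{v\in N_1}\Sym^{\kappa_v}\aA^1 ,
\]
whose volume is $G_{Q,\beta}/\prod\kappa_v!$. We claim that a sequence of such maps tends to the vertex of $C$ if and only if it tends to the vertex of $C'$. The closure of the graph is then finite over both cones, so their volumes agree and the formula follows.

To prove the claim, we take $r$ such that $\omega_Q^{-r}$ is very ample. The space $H^0(X,L)\subset H^0(\Omega,\omega^{-r})$ is $\TT$-stable, so we can choose the $x_j$ to be weight vectors. None of them vanishes at the general point $x$. Using the invariant vertical multivector field, we view a vector of weight $\chi$ as a section $\varsigma$ of a line bundle on $Q$. The corresponding coordinate of $u_f$ is
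\[
g^*\varsigma\cdot\prod_i(z-p_i)^{r+\langle\chi,v_i\rangle}.
\]
For $\chi=0$, every section $\varsigma$ of $\omega_Q^{-r}$ arises, since the log discrepancies are positive.

A sequence tends to the vertex of $C$ if and only if all the roots of these polynomials tend to $0$. In that case, the coordinates of weight $0$ show that $p_i\to0$ and that $g$ tends to the vertex. Conversely, if $g$ tends to the vertex, it converges to the constant map $q$ locally uniformly on $\PP^1\setminus0$. The roots of every $g^*\varsigma$ then tend to $0$, which proves the claim.
\end{proof}

Combining this with Theorem~\ref{main}, we get the following.

\begin{thm}[Mirror theorem]\label{mirror}
Consider a family of log Fano pairs whose central fiber has a toric bundle model over $Q$. Define the Laurent polynomial
\[
W=\sum_{v\in N_1\setminus V_0}\xi^v+\sum_{v\in V_0}\Phi_v(y)\,\xi^v ,
\]
whose coefficients lie in $\NN[y]$. For very general $s$, we have
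\[
G_{X_s,B_s}(y,\tau)=\sum_\beta G_{Q,\beta}\,\tau^{-K_Q\cdot\beta}\,\left[\xi^{c(\beta)}\right]e^{\tau W}.
\]
\end{thm}

\subsection{Cones and spherical varieties}

\begin{exa}
We check the theorem on a central fiber which is neither toric nor canonical. Let $Q=\{h=0\}\subset\PP^n$ be a smooth hypersurface of degree $n\geq3$. The family
\[
\{sw=h\}\subset\PP(1^{n+1},n)\times\aA^1
\]
degenerates $\PP^n$ to the cone over $(Q,\cO(n))$. The exceptional divisor over the vertex has log discrepancy $1/n$. Hence $W=\xi+\sum_{m=1}^nc_m\xi^{-m}$, and $c(\beta)$ is $n$ times the degree of $\beta$.

All terms in Theorem~\ref{mirror} are non-negative, and one of them is $c_m\tau^{m+1}/m!$. Since
\[
G_{\PP^n}=\sum_\delta\frac{\tau^{(n+1)\delta}}{(\delta!)^{n+1}},
\]
we get $c_m=0$ for $m<n$. Writing $G_Q=\sum g_j\tau^j$, the theorem becomes
\[
\sum_{j+\kappa=\delta}g_j\frac{c_n^\kappa}{\kappa!}=\frac{(n\delta)!}{(\delta!)^{n+1}} .
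\]
As $g_1=0$, the chart of the valuation $-n$ has $c_n=n!$ fillings. We recover Givental's formula \cite{Giv} for hypersurfaces of index one, including its exponential factor:
\[
G_Q(\tau)=e^{-n!\,\tau}\sum_\delta\frac{(n\delta)!}{(\delta!)^{n+1}}\tau^\delta .
\]
\end{exa}

\begin{cor}[Spherical varieties]
The quantum period of every spherical klt Fano variety is given by the formula of Theorem~\ref{mirror}, with $Q$ a flag variety.
\end{cor}

\begin{proof}
By \cite[Section~3]{Del}, such a variety has a special test configuration with horospherical central fiber. This is a family of klt Fano varieties whose other fibers are all isomorphic to the given one. The open orbit of a horospherical variety is a principal torus bundle over a flag variety, and a smooth projective toroidal resolution is a toric bundle model; see \cite{Pas}.
\end{proof}

\subsection{Toric varieties}
When $Q$ is a point, Theorem~\ref{mirror} says that the regularized period $\sum_d d!\,[\tau^d]G\cdot\tau^d$ is the series of constant terms of the powers of $W$. For a smooth general fiber, the existence of a Laurent polynomial with this property is known from \cite{Ton,GM}. Our description of the coefficients makes them non-negative, and it also yields the binomial rule on edges recalled in \cite[Section~1]{CKPT}.

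\begin{pro}\label{edges}
Assume that $\cB=0$, that $X_0$ is the toric variety of the spanning fan of a Fano polytope $P$, and that $X_s$ is terminal for $s\neq0$. Then $W$ has Newton polytope $P$. Along an edge of lattice length $h$, its coefficients are $\binom h0,\binom h1,\dotsc,\binom hh$.
\end{pro}

\begin{proof}
Here $N_1=(P\cap N)\setminus0$, and the vertices have coefficient $1$. This gives the first statement. Let $v$ be the $i$-th lattice point of an edge of the boundary of $P$, with $0<i<h$. Near a point of the corresponding orbit of codimension two, the index-one cover of $X_0$ is $\{z_1z_2=z_3^h\}\times\CC^{n-2}$, with coordinates $t$ on the last factor. The chart of $v$ is
\[
(w,c,t)\longmapsto(z_1,z_2,z_3,t)=(cw^i,\ w^{h-i}/c,\ w,\ t).
\]

By inversion of adjunction, $\cX$ is klt. Its local index-one cover $\cX'$ is then klt, hence Cohen--Macaulay; see \cite[Proposition~5.20, Theorems~5.22 and~5.50]{KM}. The central fiber of $\cX'$ is therefore normal, and it is the index-one cover of $X_0$. By the versal deformation of the $A_{h-1}$ singularity, $\cX'$ is given by $z_1z_2=p(z_3,t,s)$, where $p$ is monic of degree $h$ in $z_3$ and $p|_{s=0}=z_3^h$.

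The general fiber is smooth in codimension two, and the cover is \'etale over the smooth locus. So the discriminant of $p$ is not identically zero. For $t$ in a dense open set, it is a unit times a power of $s$. After a base change, we then have
\[
p=\prod_{j=1}^h\left(z_3-\gamma_j(t,s)\right)
\]
with distinct holomorphic functions $\gamma_j$.

Let $F$ be a filling. Since $A(v)=1$, the $F^*x_j$ generate $\omega_U^{-r}$. So $F$ is holomorphic, and it pulls back a local pluricanonical generator to a generator. Taking a root of the latter lifts $F$ to $\cX'$, and the lift is unique once it is fixed at $s=0$. After a reparametrization, we have $z_3=w$ and the coordinates $t$ are preserved. By unique factorization, and after absorbing a unit into $c$, we get
\[
z_1=c\prod_{j\in I}(w-\gamma_j),\qquad z_2=c^{-1}\prod_{j\notin I}(w-\gamma_j)
\]
for a unique subset $I$ with $i$ elements. Conversely, each of these maps pulls back $d\log z_1\wedge dz_3\wedge dt$ to $d\log c\wedge dw\wedge dt$, so it is a filling. Hence $\Fil(v,e)$ has $\binom hi$ elements for $e$ in a dense open subset of $E_v$.

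It remains to see that $v$ occurs. As $0$ is interior to $P$, some positive multiple of $-v$ is a sum of vertices. By the proof of Proposition~\ref{bundle}, there is then a component of some $Z_0(k',d)$ with $k'$ a positive multiple of $[v]$. It appears in the limit, by Construction~\ref{glue}.
\end{proof}

\end{document}
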